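\documentclass[reqno,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{a4wide}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\TT}{\mathscr{T}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\lf}{\mathfrak{l}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\ev}{ev}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
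\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{rmk}[equation]{Remark}

\begin{document}

\title{Hecke Modifications, Symmetric Products and the Derived Category of the Moduli Stack of Vector Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the category of perfect complexes of finite Tor-amplitude on the moduli stack of vector bundles of any rank, with fixed determinant, over a compact Riemann surface of any genus. It has a full semiorthogonal decomposition into derived categories of products of symmetric products of the surface, one for each dominant weight and each power of the determinant line bundle. After two necessary corrections to its statement, this proves the conjecture of Xu and Yau for the stack when the structure group is $SL_r$. The proof computes the leading weight of an arbitrary complex at very unstable bundles by means of a stratification by Hecke modifications. It follows that all of these complexes are built from three tautological ones, and that their cohomology is finite-dimensional.
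\end{abstract}

\section*{Introduction}

The purpose of this paper is to classify complexes of sheaves on the moduli stack $\M$ of rank $r$ vector bundles with fixed determinant over a compact Riemann surface $X$. Since $\M$ is not of finite type, some finiteness condition is needed. We consider the category $\PP$ of perfect complexes whose Tor-amplitude is bounded over all of $\M$; no bound is placed on the ranks of their terms. If $L$ is the determinant line bundle and $X^{(k)}$ the $k$th symmetric product, our main result (Theorem \ref{main}) is a full semiorthogonal decomposition
\begin{align*}
\PP = \Big\langle \, L^{\ell} \otimes D^b\big( X^{(k_1)} \times \cdots \times X^{(k_{r-1})} \big) \; : \; \ell \in \Z, \ k_1, \ldots, k_{r-1} \geq 0 \, \Big\rangle .
\end{align*}
Thus every object of $\PP$ has a canonical finite filtration whose quotients come from complexes on products of symmetric products. This is the analogue for $\M$ of Beilinson's theorem for projective space \cite{Beilinson}. It is also close in spirit to the theorem of Barth and Van de Ven on infinite-dimensional projective space \cite{BV}, in that an object is forced to be tautological merely by being defined on a space of infinite type.

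Symmetric products enter the subject through Weil's matrix divisors and Tjurin's parametrization of bundles \cite{Tjurin}. Wong \cite{Wong} took up this method for principal bundles, using symmetric products of spaces of Hecke modifications. The corresponding question for derived categories has mostly been studied on the moduli space of stable bundles. In rank two and odd degree, $D^b(X)$ was embedded by Narasimhan \cite{Narasimhan} and Fonarev--Kuznetsov \cite{FK}, the higher symmetric products by Tevelev--Torres \cite{TT} and Xu--Yau \cite{XY}, and fullness was proved by Tevelev \cite{Tevelev}. Embeddings in higher rank were found by Lee and Moon \cite{LM}.

The stack itself was considered by Xu and Yau, who constructed semiorthogonal subcategories in rank two and conjectured that, for every simple group, products of symmetric products exhaust the derived category \cite[Conjecture 1]{XY}. Xu \cite{Xu} has since developed the construction for principal bundles. What we add is fullness, which to our knowledge was not known on the stack in any rank. The conjecture has to be corrected in two ways (Remark \ref{corrections}): all powers of $L$ must be allowed, and the Tor-amplitude must be bounded. With these corrections, we prove it for $SL_r$. We do not prove fullness for other structure groups, and we do not treat the second half of the conjecture, which concerns the moduli space of stable bundles.

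Section \ref{complexes} sets conventions and attaches to a complex its weights at the bundles $V \oplus Q$, where $Q$ is a line bundle and $V$ has very negative degree.

The new ideas are in Section \ref{leading}. We study the stack of maps from $V$ to a variable bundle, which is stratified by Hecke modifications of $V$. Such spaces go back to Laumon \cite{Laumon} and Thaddeus \cite{Thaddeus}, and the use of weights to control local cohomology is due to Teleman \cite{Teleman2} (see also \cite{HL}). We show that the leading weight space of an \emph{arbitrary} object of $\PP$ is the space of maps into it from a symmetric power of an index complex. As there are no symmetric powers of negative degree, the leading weight is forced to grow linearly in $\deg V$, at an integral multiple of the rate for $L$.

Section \ref{Weyl} gives an overview of the components of the decomposition, which are defined by the Weyl modules of the current algebra. We claim no originality there: the method, based on Teleman's Borel--Weil--Bott theorem \cite{Teleman1}, is that of \cite{XY, Xu}. Proofs are included so as to have the statements in the form we need. In Section \ref{decomposition} we remove the leading weights of a complex one at a time and show that the process stops. The final section records some consequences.

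\section{Complexes on the Moduli Stack} \label{complexes}

\subsection{Notation}

Let $X$ be a smooth connected projective curve over $\C$ of genus $g \geq 0$. Fix $r \geq 2$, put $n := r-1$, and fix a line bundle $\Lambda$ on $X$ of degree $\delta$. Let $\M$ be the smooth stack of rank $r$ bundles $E$ with an isomorphism $\det E \cong \Lambda$. We also write $E$ for the universal bundle, and set $L := \det R\Gamma(X,E)^{-1}$. Pullbacks, pushforwards and tensor products of complexes are derived.

A perfect complex has \emph{amplitude} in $[a,b]$ if it is locally isomorphic to a complex of vector bundles in degrees $a, \ldots, b$. Let $\PP$ be the category of perfect complexes on $\M$ with amplitude in some finite interval. A triangulated subcategory is \emph{thick} if it is closed under direct summands. We write $\langle \, \cdot \, \rangle$ for the triangulated subcategory generated by a collection of objects, without adding summands.

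The \emph{spread} of a vector bundle is $\mu_{\max} - \mu_{\min}$. Bundles of given rank and degree with bounded spread form a quasi-compact open substack. A Harder--Narasimhan stratum with ranks $r_i$ and slopes $\mu_i$ has codimension $\sum_{i<j} r_i r_j (\mu_i - \mu_j + g - 1)$, which is at least the spread minus one. In particular, $\M$ has quasi-compact open substacks with complement of arbitrarily large codimension.

The following are standard consequences of the theory of depth and of the acyclicity lemma \cite{PS}.

\begin{lem} \label{depth}
Let $F$ be a perfect complex with amplitude in $[a,b]$ on a smooth stack.
\begin{enumerate}
\item[(a)] Removing a closed subset of codimension at least $c$ does not change $H^i(F)$ for $i \leq a + c - 2$.
\item[(b)] Every component of the support of $F$ has codimension at most $b-a$. If all of them have codimension $b-a$, then $F$ is a sheaf placed in degree $b$.
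\end{enumerate}
\end{lem}

\subsection{Weights at Unstable Bundles}

For a bundle $V$ of rank $n$ and degree $-d$, set
\begin{align*}
Q_V := \Lambda \otimes (\det V)^{-1}, \qquad E_V := V \oplus Q_V .
\end{align*}
Then $E_V$ is a point of $\M$, with the automorphisms $\gamma(t) := (t, t^{-n})$. By a \emph{weight} we will mean a weight of $\gamma$, unless another group is specified. If $F \in \PP$, we write $F_{V,k}$ for the weight $k$ part of the fibre of $F$ at $E_V$. As $V$ varies over the smooth stack of bundles of rank $n$ and degree $-d$, these are the fibres of a perfect complex $F_{d,k}$, which is a direct summand of the pullback of $F$. Define
\begin{align*}
m_F(d) := \sup \{ k \, : \, F_{d,k} \neq 0 \} .
\end{align*}
The weight of $L$ at $E_V$ is $n \chi(Q_V) - \chi(V)$, which equals
\begin{align*}
e(d) := rd + n \delta .
\end{align*}
Hence $m_{F \otimes L}(d) = m_F(d) + e(d)$.

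\begin{lem} \label{weights}
Suppose $F \in \PP$ has amplitude in $[a,b]$.
\begin{enumerate}
\item[(a)] If $F_{d,k} \neq 0$, then $F_{V,k} \neq 0$ for some $V$ of degree $-d$ and spread at most $b - a + 1$. In particular, $m_F(d) < \infty$.
\item[(b)] If $F \neq 0$, then $m_F(d) > -\infty$ for infinitely many $d > 0$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{depth}(b), the support of $F_{d,k}$ meets a Harder--Narasimhan stratum of codimension at most $b-a$. This gives the first statement of (a). The second follows because only finitely many weights occur over a quasi-compact substack.

For (b), let $E$ lie in the support of $F$. It has subbundles $V$ of rank $n$ and arbitrarily negative degree, and scaling the extension class degenerates $E$ to $E_V$. Since the support is closed, it contains $E_V$.
\end{proof}

\section{Hecke Modifications and the Leading Weight} \label{leading}

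\subsection{A Stratification by Hecke Modifications}

Fix $V$ of rank $n$ and degree $-d$. Let $\Y$ be the stack of triples $(E, \lf, \sigma)$, where $E \in \M$, $\lf$ is a one-dimensional vector space and $\sigma : V \otimes \lf \to E$ is a map of sheaves. We regard $\lf$ as a line bundle on $\Y$.

Let $\Hk_j$ be the space of Hecke modifications of $V$ of length $j$, that is, of bundles $V' \supseteq V$ with $V'/V$ of length $j$. It is a Quot scheme of $V^*$, and is smooth and projective. If $\sigma$ is injective, the saturation of its image is $V' \otimes \lf$ for some $V' \in \Hk_j$. We let $\Y_j \subseteq \Y$ be the locus where this happens for a given $j$, and $\Y_{\leq c}$ the union of $\Y_0, \ldots, \Y_c$.

\begin{lem} \label{strata}
\begin{enumerate}
\item[(a)] The open substack where $\sigma$ is injective is smooth. In it, $\Y_{\leq c}$ is open, and $\Y_j$ is smooth and locally closed of codimension $j$.
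\item[(b)] Suppose $\Hom(Q_{V'}, V') = 0$ for all $V' \in \Hk_j$. Then $\Y_j$ is the quotient by $\Gm$, acting with weight $r$, of the vector bundle on $\Hk_j$ with fibres $\Ext^1(Q_{V'}, V')$. Along the zero section, $E = E_{V'}$ with $\Gm$ acting by $\gamma$, the line $\lf$ has weight $1$, and the normal bundle of $\Y_j$ has weight $-r$.
\end{enumerate}
\end{lem}

\begin{proof}
Send an injective $\sigma$ to the pair consisting of $\lf$ and the rank one sheaf $C := \operatorname{coker} \sigma$, whose determinant is prescribed. The stack of such pairs is smooth. The map to it is smooth, because its fibres are open in the stacks of extensions of $C$ by $V \otimes \lf$, and $\Ext^2$ vanishes on a curve.

The length $j$ of the torsion subsheaf $T \subseteq C$ is upper semicontinuous. It defines the Harder--Narasimhan stratification of the stack of rank one sheaves, whose strata are smooth with normal spaces $\Ext^1(T, C/T)$, of dimension $j$. The preimages of these strata are the $\Y_j$, which proves (a).

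A point of $\Y_j$ consists of $\lf$, a modification $V'$, and an extension
\begin{align*}
0 \to V' \otimes \lf \to E \to Q_{V'} \otimes \lf^{-n} \to 0 ,
\end{align*}
whose class lies in $\Ext^1(Q_{V'}, V') \otimes \lf^{r}$. Here $T = (V'/V) \otimes \lf$, so the normal space is $\Ext^1(V'/V, Q_{V'}) \otimes \lf^{-r}$. This gives (b).
\end{proof}

\subsection{The Leading Weight Space}

Consider the index complex $H_V := R\Gamma(X, V^* \otimes E)$ on $\M$ and its symmetric powers
\begin{align*}
S^k_V := \Sym^k H_V = R\Gamma\big( X^k, (V^* \otimes E)^{\boxtimes k} \big)^{\mathfrak{S}_k} .
\end{align*}
The complex $S^k_V$ has amplitude in $[0,k]$. We put $S^k_V := 0$ for $k < 0$. On $\Y$ there is a tautological map $\sigma^k : \lf^k \to S^k_V$, so for $F \in \PP$ we obtain
\begin{align} \label{pullback}
\Ext^i(S^k_V, F) \to H^i(\Y, F \otimes \lf^{-k}) .
\end{align}
Restricting further to the inclusion $V \subseteq E_V$ gives an evaluation map
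\begin{align*}
\ev : \Ext^i(S^k_V, F) \to H^i(F_{V,k}) .
\end{align*}
It is natural in $F$, and equivariant for the automorphisms of $V$.

\begin{prop} \label{formula}
Given integers $a \leq q$ and $\beta, k_0 \geq 0$, there are constants $c, d_0 \geq 1$ with the following property. Let $V$ have spread at most $\beta$ and degree $-d$, with $d \geq d_0$. Let $F \in \PP$ have amplitude in $[a, \infty)$, and let $k \leq k_0$ be an integer such that
\begin{align} \label{hypothesis}
m_F(d) \leq k, \qquad m_F(d-j) < k + rj \quad (1 \leq j \leq c) .
\end{align}
Then $\ev$ is bijective for all $i \leq q$.
\end{prop}

It is essential that $c$ and $d_0$ do not depend on $F$, and that $k$ may be negative.

\begin{proof}
Put $c := q - a + k_0 + 2$. We begin by choosing $d_0$. If $d$ is large, then $\deg Q_{V'} > \mu_{\max}(V')$ for all $V' \in \Hk_j$ with $j \leq c$, so Lemma \ref{strata}(b) applies to these strata. For any point of $\Y_{\leq c}$ we then have $\mu_{\min}(E) \geq \mu_{\min}(V') \geq \mu_{\min}(V)$, whence $\mu_{\min}(V^* \otimes E) \geq -\beta$. Therefore
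\begin{align} \label{h1}
h^1(V^* \otimes E) \leq C \quad \text{on } \Y_{\leq c},
\end{align}
where $C$ depends only on $\beta$, $r$ and $g$. Fix a quasi-compact open $\U \subseteq \M$ whose complement has codimension at least $c + C$, and a reduced divisor $Z \subseteq X$ of degree $c$. Take $d_0$ so large that, in addition, $H^1(X, V^* \otimes E(-Z)) = 0$ for all $E \in \U$.

We now pass from $\M$ to the point $E_V$ in three steps, all of them compatible with (\ref{pullback}). Throughout, $i \leq q$.

\emph{Step 1.} Over $\U$, the complex $H_V$ is a vector bundle, and the preimage $\Y_\U$ of $\U$ is the quotient of its total space by scaling. Hence
\begin{align*}
H^i(\Y_\U, F \otimes \lf^{-k}) = H^i\big(\U, F \otimes (S^k_V)^\vee \big) ,
\end{align*}
both sides being zero if $k<0$. The complex on the right has amplitude in $[a - k_0, \infty)$. By Lemma \ref{depth}(a), this group is $\Ext^i(S^k_V, F)$.

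\emph{Step 2.} We claim that $\Y_\U \cap \Y_{\leq c}$ has complement of codimension at least $c$ in each of the smooth stacks $\Y_\U$ and $\Y_{\leq c}$.

For $E \in \U$, the map $\Hom(V,E) \to \Hom(V,E)|_Z$ is surjective. A map $\sigma$ which is not injective drops rank at every point of $Z$, so such maps have codimension at least $c$ in $\Y_\U$. The strata $\Y_j$ with $j > c$ have codimension greater than $c$. This proves the claim for $\Y_\U$.

Next, put $\chi := \chi(V^* \otimes E)$. Using a local two-term presentation of $H_V$, we see that every component of $\Y$ has dimension at least $\dim \M + \chi - 1$. By (\ref{h1}), the fibres of $\Y_{\leq c} \to \M$ have dimension at most $\chi + C - 1$. So the preimage of $\M \setminus \U$ has codimension at least $c$ in $\Y_{\leq c}$.

By the claim and Lemma \ref{depth}(a), we have $H^i(\Y_\U, F \otimes \lf^{-k}) = H^i(\Y_{\leq c}, F \otimes \lf^{-k})$.

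\emph{Step 3.} Let $j \leq c$ and let $K$ be a perfect complex on $\Y_j$ whose weights along the zero section are at most $0$. Near any point of $\Hk_j$, it is represented by a complex of graded free modules with generators of weight at most $0$. Linear functions on the fibres of $\Y_j$ have weight $-r$. It follows that $R\Gamma(\Y_j, K)$ is the cohomology on $\Hk_j$ of the weight zero part of the restriction of $K$.

For $1 \leq j \leq c$, let $N$ be the normal bundle of $\Y_j$. The cohomology of $F \otimes \lf^{-k}$ on $\Y_{\leq j}$ with supports in $\Y_j$ has an exhaustive filtration, by order of pole, with quotients
\begin{align*}
R\Gamma\big( \Y_j, F \otimes \lf^{-k} \otimes \det N \otimes \Sym^p N \big)[-j], \qquad p \geq 0 .
\end{align*}
Along the zero section these coefficients have weights at most $m_F(d-j) - k - rj$, which is negative by (\ref{hypothesis}). So the local cohomology vanishes, and we may replace $\Y_{\leq c}$ by $\Y_0$. Finally, $\Hk_0$ is a point and $m_F(d) \leq k$, so $R\Gamma(\Y_0, F \otimes \lf^{-k}) = F_{V,k}$.
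\end{proof}

For a line bundle $A$ on $X$, let $A^{(k)}$ be the descent of $A^{\boxtimes k}$ to $X^{(k)}$. Using these line bundles, we can remove the restriction on the degree $i$.

\begin{cor} \label{finite}
Let $F \in \PP$ have amplitude in $[a,b]$, let $k \geq 0$, and suppose $m_F(d) \leq k$ for all $d \geq d_1$.
\begin{enumerate}
\item[(a)] For every $V$, the total space $\Ext^*(S^k_V, F)$ is finite-dimensional and vanishes in degrees above $b$.
\item[(b)] If $m_F(d) < k$ for all large $d$, then $\Ext^*(S^k_V, F) = 0$ for every $V$.
\item[(c)] If $V$ has spread at most $\beta$ and $d = -\deg V$ exceeds a bound depending only on $a, b, k, d_1, \beta$, then $\ev$ is bijective in all degrees.
\end{enumerate}
\end{cor}

\begin{proof}
Let $A$ be a globally generated line bundle on $X$. Then $A^{(k)}$ is globally generated, so it has $k+1$ sections with no common zero. Pull back their exact Koszul complex to $X^k$, tensor it with $(V^* \otimes E)^{\boxtimes k}$, and take invariant cohomology. This exhibits $S^k_V$ as an iterated extension of copies of
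\begin{align*}
S^k_{V \otimes A^{-j}}[1-j], \qquad 1 \leq j \leq k+1 .
\end{align*}
Fix $i$, and take $\deg A$ so large that Proposition \ref{formula} applies to each $V \otimes A^{-j}$ with $q = \max(b, i+k)$. Then $\Ext^i(S^k_V, F)$ is built from subquotients of finitely many copies of the spaces $H^{i+j-1}(F_{V \otimes A^{-j}, k})$. These are finite-dimensional and vanish unless $a - k \leq i \leq b$. Under the assumption in (b), they all vanish for $\deg A$ large. Part (c) follows from (a) and Proposition \ref{formula} with $q = b$.
\end{proof}

\subsection{The Level of a Complex}

We now apply Proposition \ref{formula} with $k$ negative.

\begin{prop} \label{level}
Let $F \in \PP$ be non-zero. There is a unique integer $\ell$ for which
\begin{align*}
k := \limsup_{d \to \infty} \big( m_F(d) - \ell e(d) \big)
\end{align*}
is finite. Moreover, $k \geq 0$.
\end{prop}

We call $\ell$ the \emph{level} of $F$ and $k$ its \emph{height}.

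\begin{proof}
Write $m_\ell(d) := m_F(d) - \ell e(d)$, and let $F$ have amplitude in $[a,b]$. Take $c$ and $d_0$ from Proposition \ref{formula} with $q = b$, $\beta = b - a + 1$ and $k_0 = 0$. Enlarge $d_0$ so that $e(d) > 0$ for $d \geq d_0 - c$. We claim that for every integer $\ell$ and every $d \geq d_0$,
\begin{align} \label{descent}
-\infty < m_\ell(d) < e(d) \quad \Longrightarrow \quad m_\ell(d-j) \geq m_\ell(d) \ \text{ for some } 1 \leq j \leq c .
\end{align}
Indeed, let $F' := F \otimes L^{-\ell-1}$, which has the same amplitude as $F$, and put $k' := m_{F'}(d) = m_\ell(d) - e(d)$. By Lemma \ref{weights}(a), $F'_{V,k'} \neq 0$ for some $V$ of degree $-d$ and spread at most $\beta$. On the other hand, $S^{k'}_V = 0$ because $k' < 0$. Therefore (\ref{hypothesis}) must fail, and $m_{F'}(d-j) \geq k' + rj$ for some $1 \leq j \leq c$. Since $e(d-j) = e(d) - rj$, this is (\ref{descent}).

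Choose $\ell_1$ such that $m_{\ell_1}(d) < 0$ for $d_0 - c \leq d < d_0$. Then $m_{\ell_1}(d) < 0$ for all $d \geq d_0$ as well. If not, take the least counterexample $d$, and choose $\ell \geq \ell_1$ with $0 \leq m_\ell(d) < e(d)$. By (\ref{descent}) we have $m_{\ell_1}(d-j) \geq m_\ell(d-j) \geq 0$, which is a contradiction.

The same argument for the dual $F^\vee$ gives an $\ell_2$ such that all weights of $F$ exceed $\ell_2 e(d)$ for large $d$. By Lemma \ref{weights}(b), $m_{\ell_2}(d) \geq 0$ for infinitely many $d > 0$.

Hence there is a largest $\ell$ such that $m_\ell(d) \geq 0$ for infinitely many $d > 0$. For this $\ell$ and all large $d$, we have $m_\ell(d) < e(d)$. By (\ref{descent}), $m_\ell(d)$ is then at most the maximum of the preceding $c$ values, so $m_\ell$ is bounded above. Thus $0 \leq k < \infty$. Uniqueness holds because $e(d) \to \infty$.
\end{proof}

\section{Overview of Weyl Bundles} \label{Weyl}

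\subsection{Weyl Modules}

Let $G = SL_r$, with Lie algebra $\g$, diagonal subalgebra $\mathfrak{t}$ and strictly upper triangular subalgebra $\mathfrak{n}$. We identify dominant weights with partitions $\lambda = (\lambda_1 \geq \cdots \geq \lambda_n \geq \lambda_r = 0)$, and put
\begin{align*}
k_i := \lambda_i - \lambda_{i+1}, \qquad |\lambda| := \lambda_1 + \cdots + \lambda_n, \qquad X^{(\lambda)} := X^{(k_1)} \times \cdots \times X^{(k_n)} .
\end{align*}
Then $\dim X^{(\lambda)} = \lambda_1$. A point of $X^{(\lambda)}$ is a divisor $D = \sum_x \lambda(x) \, x$ with dominant weights as coefficients, where $\sum_x \lambda(x) = \lambda$. We write $\lambda \leq \mu$ if $\mu - \lambda$ is a sum of positive roots. Since $|\lambda|$ is the pairing of $\lambda$ with the dominant cocharacter $\gamma$, this implies $|\lambda| \leq |\mu|$. The irreducible representation of highest weight $\lambda$ is denoted $R(\lambda)$.

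For a commutative algebra $A$, the \emph{global Weyl module} $\WW_A(\lambda)$ is the $\g \otimes A$-module generated by a vector $w$ of $\mathfrak{t}$-weight $\lambda$, subject to the conditions that $(\mathfrak{n} \otimes A) w = 0$ and that the weights $\lambda - (k_i+1)\alpha_i$ do not occur, where the $\alpha_i$ are the simple roots. For $A = \C[t]$ it is graded, and we omit the subscript. The \emph{local Weyl module} $W(\lambda)$ is the quotient of $\WW(\lambda)$ by the relation $(\mathfrak{t} \otimes t\C[t]) w = 0$. It has $R(\lambda)$ as a quotient, and its other composition factors are $R(\mu)$ with $\mu < \lambda$.

\begin{thm} \label{cited}
\begin{enumerate}
\item[(a)] \cite{FL, CFK} Let $A$ be the coordinate ring of a smooth affine curve $X'$. Then $\WW_A(\lambda)$ is a finitely generated module over $\OO(X'^{(\lambda)})$, compatibly with the action of $\g \otimes A$. Its $\lambda$-weight space is free of rank one, and is generated by $w$ under $\mathfrak{t} \otimes A$. Its fibre at $D$ is $W_D := \bigotimes_x W(\lambda(x))$, where $\g \otimes A$ acts on the factor at $x$ through a local coordinate.
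\item[(b)] \cite{CL} We have $\dim W(\lambda) = \prod_i \binom{r}{i}^{k_i}$. In particular, the module in (a) is locally free.
\item[(c)] \cite{BBCKL, CI} The kernel of the map from the projective graded module $U(\g[t]) \otimes_{U(\g)} R(\lambda)$ onto $\WW(\lambda)$ has a separated descending filtration whose quotients are sums of shifts of modules $\WW(\nu)$ with $\nu > \lambda$.
\end{enumerate}
\end{thm}

\begin{lem} \label{localExt}
In the category of rational $G[[t]]$-modules, $\Ext^*(W(\lambda), W(\mu)) = 0$ unless $\lambda \leq \mu$, and $\Ext^*(W(\lambda), W(\lambda)) \cong \bigwedge^* \C^{\lambda_1}$ as graded vector spaces.
\end{lem}

\begin{proof}
These groups are the sums, over all shifts, of the Ext groups of graded $\g$-integrable $\g[t]$-modules. Let $M$ be a finite-dimensional graded module with no weight greater than $\nu$. Then $\Hom(\WW(\nu), M)$ is the degree zero part of the weight space $M_\nu$.

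We claim that $\Ext^i(\WW(\nu), M) = 0$ for $i > 0$, and use induction on $i$. This group is a quotient of $\Ext^{i-1}(K, M)$, where $K$ is the kernel in Theorem \ref{cited}(c) for the weight $\nu$. The terms far down the filtration of $K$ lie in high degrees, so they have no Ext with $M$. Each of the finitely many remaining quotients $\WW(\nu')$ has no Hom to $M$, because $M_{\nu'} = 0$, and no higher Ext in degree $i-1$, by induction. This proves the claim.

By Theorem \ref{cited}(a) and (b), $\WW(\lambda)$ is free over a polynomial ring in $\lambda_1$ variables, and $W(\lambda)$ is its fibre at the origin. So $W(\lambda)$ has a Koszul resolution by shifts of $\WW(\lambda)$. Apply the claim to $M = W(\mu)$. If $\lambda \not\leq \mu$, it has no weight $\geq \lambda$. If $\mu = \lambda$, its $\lambda$-weight space is a line on which the variables act by zero.
\end{proof}

\subsection{The Associated Bundles}

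Let $E_0 := \OO^{\oplus n} \oplus \Lambda$ and $\mathcal{G} := SL(E_0)$, so that $\M$ is the stack of $\mathcal{G}$-torsors. For a finite set $Z \subseteq X$, put $G_Z := \prod_{x \in Z} \mathcal{G}(\widehat{\OO}_x) \cong G[[t]]^Z$. A finite-dimensional rational $G_Z$-module $M$ gives a vector bundle $\E(M)$ on $\M$. The following is a form of Teleman's theorem \cite{Teleman1}.

\begin{prop} \label{BWB}
The natural map $H^*(G_Z, M) \to H^*(\M, \E(M))$ is an isomorphism.
\end{prop}

\begin{proof}
By the five lemma we may take $M$ irreducible. Let $I \subseteq G_Z$ be the product of the Iwahori subgroups and $\M^I$ the stack of bundles with full flags along $Z$. By the Borel--Weil theorem, it suffices to treat the maps $H^*(I, \chi) \to H^*(\M^I, \OO(\chi))$ for characters $\chi = (\chi_x)$ of $I$.

For each $x \in Z$ and each simple affine root there is a minimal parahoric subgroup $P \supseteq I$, and $\pi : \M^I \to \M^P$ is the associated $\mathbb{P}^1$-bundle of Hecke modifications. If $\OO(\chi)$ has degree $m \geq -1$ on the fibres, then
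\begin{align*}
\pi_* \OO(\chi) \cong \pi_* \big( \OO(\chi) \otimes \omega_\pi^{m+1} \big)[1],
\end{align*}
and both sides vanish if $m = -1$. This isomorphism comes from the corresponding one for induction from $I$ to $P$, so it is compatible with the maps under consideration.

These moves reflect $\chi_x + \rho$ in the walls of the fundamental alcove of size $r$. The only integral weight in the interior of that alcove is $\rho$. So we are reduced either to the case $m = -1$ or to the case $\chi = 0$. In the latter, both sides are $\C$: the first by Lemma \ref{localExt} with $\lambda = 0$, and the second by Corollary \ref{finite}(c) with $F = \OO$ and $k = 0$.
\end{proof}

We now let the points move. The definition of the global Weyl module uses only the weight decomposition of the Lie algebra, so it applies to the sections of $\mathfrak{sl}(E_0)$ over any affine open set on which $\Lambda$ is trivial. By Theorem \ref{cited}, these modules glue to a vector bundle on $X^{(\lambda)}$.

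Let $\mathcal{D} \subseteq X \times X^{(\lambda)}$ be the sum of the universal divisors. For large $p$, the action on this bundle factors through the Lie algebra of the smooth group scheme $J \to X^{(\lambda)}$ of sections of $\mathcal{G}$ over $p\mathcal{D}$, and it integrates on each fibre. The integrated action is algebraic on the big cell $\Omega \subseteq J$, where it is a product of exponentials of root vectors. It is therefore algebraic on $J$, since the multiplication map $\Omega \times_{X^{(\lambda)}} \Omega \to J$ is smooth and surjective.

Twisting by the universal torsor gives the \emph{Weyl bundle} $\W_\lambda$ on $X^{(\lambda)} \times \M$, whose restriction over $D$ is $\W_D := \E(W_D)$. For instance, $\W_{(1)} = E$. We define
\begin{align*}
\Phi_\lambda : D^b(X^{(\lambda)}) \to \PP, \qquad \Phi_\lambda(B) := R\Gamma\big( X^{(\lambda)}, B \otimes \W_\lambda \big) .
\end{align*}
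The weights of $\Phi_\lambda(B)$ at every $E_V$ lie between $-n|\lambda|$ and $|\lambda|$. At a split bundle $A_1 \oplus \cdots \oplus A_r$, the $\lambda$-weight line of $\W_\lambda$ for the diagonal torus is the line bundle
\begin{align} \label{topline}
A_1^{(k_1)} \boxtimes (A_1 \otimes A_2)^{(k_2)} \boxtimes \cdots \boxtimes (A_1 \otimes \cdots \otimes A_n)^{(k_n)} .
\end{align}

\subsection{Semiorthogonality}

By a \emph{kernel} we will mean an external tensor product $\V$ of Weyl bundles and their duals. It is a vector bundle on $Y \times \M$, where $Y$ is a product of symmetric products. Let $p : Y \times \M \to Y$ be the projection.

\begin{lem} \label{coherence}
If $\V$ is a kernel and $\ell \geq 0$, then $p_*(\V \otimes L^\ell)$ lies in $D^b(Y)$.
\end{lem}

\begin{proof}
This is the finiteness argument of Teleman and Woodward \cite[\S1]{TW}. The cohomology with supports in the Harder--Narasimhan stratum of type $\xi$ is filtered, and the quotients are computed on the stack of associated graded bundles. Their coefficients are $\V \otimes L^\ell$ times a determinant, times symmetric powers of a complex on which $\xi$ has negative weights.

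The determinant has $\xi$-weight $-\sum_{\alpha(\xi) > 0} \alpha(\xi)(\alpha(\xi) + g - 1)$. The $\xi$-weight of $L^\ell$ is at most zero, and those of $\V$ are $O(|\xi|)$. So only finitely many quotients, on finitely many strata, have a part of weight zero. Each of them contributes a bounded coherent complex, because the stack of associated graded bundles has a projective good moduli space.
\end{proof}

Let $\TT \subseteq \PP$ be the thick subcategory generated by the objects $R\Gamma(Y, B \otimes \V)$, with $\V$ a kernel and $B \in D^b(Y)$. By the lemma and Serre duality on $Y$, the complexes $p_*(\V^\vee \otimes F)$ and $p_*(\V \otimes F^\vee)$ are bounded and coherent for $F \in \TT$. Hence Ext groups in $\TT$ are finite-dimensional, and the functor $D^b(Y) \to \TT$ defined by $\V$ has both adjoints. By Nakayama's lemma, an object of $\TT$ is orthogonal, on either side, to the image of this functor as soon as it is orthogonal to all the bundles $\V_y$, $y \in Y$.

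\begin{prop} \label{semiorthogonal}
Each $\Phi_\lambda$ is fully faithful. If $\DD_\lambda$ denotes its image, then $\Ext^*(\DD_\lambda, \DD_\mu) = 0$ unless $\lambda \leq \mu$.
\end{prop}

\begin{proof}
For $D \in X^{(\lambda)}$ and $D' \in X^{(\mu)}$, Proposition \ref{BWB} gives
\begin{align*}
\Ext^*(\W_D, \W_{D'}) = \bigotimes_x \Ext^*\big( W(\lambda(x)), W(\mu(x)) \big) .
\end{align*}
By Lemma \ref{localExt}, this vanishes unless $\lambda(x) \leq \mu(x)$ for all $x$, which proves the second statement. If $\mu = \lambda$, it vanishes for $D \neq D'$, and is $\bigwedge^* \C^{\lambda_1}$ for $D = D'$.

For the first statement we follow Bondal and Orlov \cite{BO}. Fix $D$, and let $K \in D^b(X^{(\lambda)})$ be the image of $\W_D$ under the left adjoint of $\Phi_\lambda$, so that $\RHom(K, B) = \RHom(\W_D, \Phi_\lambda B)$. By the computation above, $K$ is supported at $D$, has amplitude in $[-\lambda_1, 0]$, and satisfies $\Hom(K, \OO_D) = \C$. By Lemma \ref{depth}(b), it is the structure sheaf of a subscheme supported at $D$.

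If this subscheme were not reduced, it would contain a subscheme $v$ of length two. The identity of $\W_D$ would then lift to $\Phi_\lambda(\OO_v)$. By Proposition \ref{BWB}, the restriction of the global Weyl module to $v$ would be a split extension of $W_D$ by itself. This is impossible, because its $\lambda$-weight space is two-dimensional and is generated by one vector under $\mathfrak{t} \otimes A$.

Hence the counit $K \to \OO_D$ is an isomorphism, and $\RHom(\OO_D, B) \to \RHom(\W_D, \Phi_\lambda B)$ is an isomorphism for all $D$ and $B$. If $\Psi$ is the right adjoint of $\Phi_\lambda$, the cone of $B \to \Psi \Phi_\lambda B$ is therefore orthogonal to all skyscraper sheaves, and so is zero.
\end{proof}

\section{Decomposition of the Category} \label{decomposition}

\subsection{Outline}

Fix a total order on partitions which refines both the dominance order and the order by $|\lambda|$. Order the pairs $(\ell, \lambda)$ lexicographically. We can now state the main result.

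\begin{thm} \label{main}
The subcategories $L^\ell \otimes \DD_\lambda \simeq D^b(X^{(\lambda)})$, where $\ell \in \Z$ and $\lambda$ is a dominant weight of $SL_r$, form a full semiorthogonal decomposition of $\PP$. More precisely:
\begin{enumerate}
\item[(a)] $\Ext^*(L^\ell \otimes \DD_\lambda, L^{\ell'} \otimes \DD_\mu) = 0$ unless $\ell < \ell'$, or $\ell = \ell'$ and $\lambda \leq \mu$;
\item[(b)] every object of $\PP$ is a finite iterated extension of objects $L^\ell \otimes \Phi_\lambda(B)$.
\end{enumerate}
\end{thm}

Put $\A_k := \langle \DD_\lambda : |\lambda| = k \rangle$. We will show that $\A_k$ is generated by the complexes $S^k_V$. Corollary \ref{finite} then allows us to project a complex of level $0$ and height $k$ to $\A_k$, and shows that what remains has smaller height or smaller level. The projection is supplied by the following lemma.

\begin{lem} \label{projection}
Let $\Pi$ be a finite set of partitions and let $F \in \PP$. Suppose $\Ext^*(T, F)$ is finite-dimensional for all $T \in \DD_\lambda$, $\lambda \in \Pi$. Then there is a triangle $T \to F \to F'$ with $T \in \langle \DD_\lambda : \lambda \in \Pi \rangle$ and $\Ext^*(\DD_\lambda, F') = 0$ for all $\lambda \in \Pi$.
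\end{lem}

\begin{proof}
Let $\lambda$ be the last element of $\Pi$. On the derived category of a smooth projective variety, every contravariant cohomological functor of finite type is representable \cite{BvdB}. Applying this to $B \mapsto \Hom(\Phi_\lambda B, F)$ gives a map $\Phi_\lambda(B) \to F$ whose cone is right orthogonal to $\DD_\lambda$. The cone still satisfies the finiteness assumption, so we may continue with the next element of $\Pi$. By Proposition \ref{semiorthogonal}, the later steps preserve orthogonality to $\DD_\lambda$.
\end{proof}

\subsection{Generators}

Fix $x \in X$, and put $V_j := \OO(-jx)^{\oplus n}$.

\begin{prop} \label{generators}
For every $V$ and $k \geq 0$, we have $S^k_V \in \A_k$. Conversely, $\A_k$ is contained in the thick subcategory generated by the $S^k_{V_j}$, $j \geq 1$.
\end{prop}

\begin{proof}
Put $\A_{\leq k} := \langle \DD_\lambda : |\lambda| \leq k \rangle$. We first note that $\A_{\leq k}$ contains the bundle associated to any irreducible module $\bigotimes_y R(\lambda(y))$ with $\sum_y |\lambda(y)| \leq k$. This follows by induction on the weights, because such a module is a quotient of $W_D$, and all the other composition factors of $W_D$ are smaller. Therefore $\A_{\leq k}$ contains all the bundles $E_{y_1} \otimes \cdots \otimes E_{y_k}$.

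Let $F$ be a direct summand of $S^k_V$. It is then a summand of an object in the image of the functor with kernel $E^{\boxtimes k}$, so it lies in $\TT$. Take the triangle $T \to F \to F'$ of Lemma \ref{projection} for $\A_{\leq k}$. The object $F' \in \TT$ is right orthogonal to the bundles $E_{y_1} \otimes \cdots \otimes E_{y_k}$, hence to the whole image of that functor, and in particular to $F$. It is also right orthogonal to $T$. So $F' = 0$ and $F \in \A_{\leq k}$. By Corollary \ref{finite}(b), $F$ is left orthogonal to $\DD_\lambda$ for $|\lambda| < k$. It follows that $F \in \A_k$.

For the converse, let $\mu$ be a partition with $|\mu| = k$, and consider the summand
\begin{align*}
P_{\mu, j} := \bigotimes_{i=1}^n \Sym^{\mu_i} R\Gamma\big( X, E(jx) \big)
\end{align*}
of $S^k_{V_j}$. Let $|\lambda| = k$ and $D \in X^{(\lambda)}$. We apply Corollary \ref{finite}(c) to $\W_D$, and use the equivariance of $\ev$ under the diagonal automorphisms of $V_j$. For $j$ larger than a bound independent of $D$, we find that $\RHom(P_{\mu,j}, \W_D)$ is the $\mu$-weight space, for the diagonal torus, of the fibre of $\W_D$ at $E_{V_j}$.

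This space is zero unless $\mu \leq \lambda$. So $P_{\mu,j}$ is left orthogonal to all the $\DD_\lambda$ which precede $\DD_\mu$, and there is a triangle
\begin{align} \label{triangle}
P' \to P_{\mu,j} \to \Phi_\mu(B_j),
\end{align}
with $P'$ in the span of the components of $\A_k$ which follow $\DD_\mu$. By adjunction, $B_j^\vee = p_*(P_{\mu,j}^\vee \otimes \W_\mu)$. Evaluation at $E_{V_j}$ maps this complex to the line bundle (\ref{topline}) for the weight $\mu$, and we have just seen that the map is an isomorphism on every fibre. Thus $B_j$ is the $j$th power of the ample line bundle
\begin{align*}
\OO(x)^{(k_1)} \boxtimes \OO(2x)^{(k_2)} \boxtimes \cdots \boxtimes \OO(nx)^{(k_n)}
\end{align*}
on $X^{(\mu)}$. The large powers of an ample line bundle generate the derived category as a thick subcategory \cite{Orlov}. By (\ref{triangle}) and descending induction on $\mu$, the thick subcategory generated by the $S^k_{V_j}$ contains every $\DD_\mu$ with $|\mu| = k$.
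\end{proof}

\subsection{Proof of the Theorem}

\begin{proof}[Proof of Theorem \ref{main}]
For (a), the case $\ell = \ell'$ is Proposition \ref{semiorthogonal}. If $\ell' < \ell$ and $F \in L^{\ell' - \ell} \otimes \DD_\mu$, then $m_F(d) \to -\infty$. By Corollary \ref{finite}(b) and Proposition \ref{generators}, $F$ is right orthogonal to every $\A_k$.

For (b), let $\PP_{\geq \ell_0}$ be the category of those $F \in \PP$ for which there is a constant $C$ such that, for all large $d$, every weight of $F$ in degree $-d$ is at least $\ell_0 e(d) - C$. This is a triangulated subcategory, and it contains $L^\ell \otimes \DD_\lambda$ for $\ell \geq \ell_0$. By Lemma \ref{weights}(b), its non-zero objects have level at least $\ell_0$. By Proposition \ref{level} applied to $F^\vee$, every $F \in \PP$ lies in some $\PP_{\geq \ell_0}$.

Fix $\ell_0$. We prove (b) for non-zero $F \in \PP_{\geq \ell_0}$ by induction on the pair $(\ell, k)$ consisting of its level and its height. Since $\ell \geq \ell_0$ and $k \geq 0$, these pairs are well-ordered lexicographically.

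Put $F_0 := F \otimes L^{-\ell}$, so that $m_{F_0}(d) \leq k$ for all large $d$. By Corollary \ref{finite}(a) and Proposition \ref{generators}, $\Ext^*(T, F_0)$ is finite-dimensional for every $T \in \A_k$. Lemma \ref{projection} gives a triangle
\begin{align*}
T \to F_0 \to F_1, \qquad T \in \A_k, \qquad \Ext^*(\A_k, F_1) = 0 .
\end{align*}
The weights of $T$ are at most $k$, so $m_{F_1}(d) \leq k$ for large $d$.

Let $F_1$ have amplitude in $[a,b]$. By Proposition \ref{generators}, $\Ext^*(S^k_V, F_1) = 0$ for every $V$. By Corollary \ref{finite}(c), it follows that $(F_1)_{V,k} = 0$ for all $V$ of spread at most $b - a + 1$ and sufficiently negative degree. By Lemma \ref{weights}(a), this means that $m_{F_1}(d) < k$ for all large $d$.

Therefore $F_1 \otimes L^\ell$ is zero, or has level less than $\ell$, or has level $\ell$ and height less than $k$. It lies in $\PP_{\geq \ell_0}$, because $F$ and $T \otimes L^\ell$ do. By induction it satisfies (b), and hence so does $F$.
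\end{proof}

\section{Consequences}

Atiyah and Bott \cite{AB} showed that tautological classes generate the cohomology of the stack of bundles. Theorem \ref{main} gives the corresponding statement for complexes. It also extends the finiteness theorem of \cite{TW} from admissible tautological complexes to all of $\PP$.

\begin{cor} \label{consequences}
\begin{enumerate}
\item[(a)] Fix $x \in X$. The smallest thick subcategory of $\PP$ which is closed under tensor products and contains $L^{\pm 1}$, $E_x$ and $R\Gamma(X,E)$ is $\PP$ itself.
\item[(b)] For every $F \in \PP$, the total cohomology $H^*(\M, F)$ is finite-dimensional.
\item[(c)] For every $i$, we have $K_i(\PP) \cong \bigoplus_\lambda K_i(X^{(\lambda)}) \otimes \Z[L^{\pm 1}]$.
\item[(d)] If $X = \mathbb{P}^1$, then $\PP$ has a full (infinite) exceptional collection.
\end{enumerate}
\end{cor}

\begin{proof}
The complex $R\Gamma(X, E(jx))$ is an iterated extension of $R\Gamma(X,E)$ and copies of $E_x$, and $S^k_{V_j}$ is a summand of a sum of its tensor powers. So (a) follows from Proposition \ref{generators} and Theorem \ref{main}.

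For (b), it suffices to take $F \in L^\ell \otimes \DD_\lambda$. If $\ell \geq 0$, use Lemma \ref{coherence}. If $\ell < 0$, the cohomology vanishes by Theorem \ref{main}(a), since $\OO \in \DD_0$.

Part (c) holds because $K$-theory is additive for semiorthogonal decompositions and commutes with filtered unions. In (d), each $X^{(\lambda)}$ is a product of projective spaces.
\end{proof}

These results apply to every coherent sheaf of finite Tor-dimension on $\M$. An example is the structure sheaf of any Cohen--Macaulay closed substack of pure codimension, whether or not it is defined by a tautological condition.

\begin{rmk} \label{corrections}
In \cite[Conjecture 1]{XY}, the components with $0 \leq \ell < 2r$ are predicted to generate the whole bounded derived category of coherent sheaves on $\M$. Both of our changes to this statement are necessary. By Theorem \ref{main}(a), $L^{2r}$ is left orthogonal to all of those components, so it is not in their span. Also, let $\mathcal{Z}_u \subseteq \M$ be the reduced closed substack of bundles of spread at least $u$. Then $\bigoplus_{u \geq 1} \OO_{\mathcal{Z}_u}$ is a coherent sheaf, since the sum is locally finite. It has unbounded Tor-dimension by Lemma \ref{depth}(b), so it is not in the span of the components even when all $\ell$ are allowed.
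\end{rmk}

\begin{rmk}
The obstacle to proving fullness for other structure groups lies in Proposition \ref{formula}. We used that a reduction to the parabolic subgroup of type $(r-1,1)$, with fixed Levi part, is a point of a smooth linear space, namely $\Hom(V,E)$. For a general group, this space is replaced by a singular space of quasi-maps, and one would have to show that functions on it form tautological complexes. For the trivial bundle on $\mathbb{P}^1$, the relation between such functions and Weyl modules was established by Braverman and Finkelberg \cite{BF}. We do not know the required statement in higher genus.
\end{rmk}

\end{document}
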